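# The visual boundary of a CAT(0) group determines its asymptotic dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group acting geometrically on a CAT(0) space $X$ has asymptotic dimension exactly $\dim\partial X+1$. The second half of the proof also computes the asymptotic dimension of the mapping class group of a closed surface.

## 1 Introduction

Let $G$ act geometrically on a proper CAT(0) space $X$. How much of the large-scale geometry of $G$ can be read from the visual boundary $\partial X$? Ruane [R] identified $G$ when $\partial X$ is a circle or the suspension of a Cantor set. The groups that occur are virtually $\mathbb Z^2$, Fuchsian, or virtually $F\times\mathbb Z$ with $F$ free, and all have asymptotic dimension two. For an arbitrary boundary one cannot expect a list of groups, but one can still ask for this number.

For hyperbolic groups, Buyalo and Lebedeva [BL] proved Gromov's conjecture that $\operatorname{asdim}G=\dim\partial G+1$. For CAT(0) groups the corresponding lower bound follows from [GO, D1]. Upper bounds are known for Coxeter groups [DJ, D2] and for cube complexes [W], and three-dimensional CAT(0) manifolds are treated in [PS]. The bounds for Coxeter groups and cube complexes can be far from $\dim\partial X+1$. In general even finiteness is recorded as open [Mor, BCGO]. We determine the exact value.

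**Theorem 4.7.** *If $G$ acts geometrically on a proper CAT(0) space $X$, then $\operatorname{asdim}G=\dim\partial X+1$.*

We use two standard facts of CAT(0) geometry. The first is that geodesics that make a small angle at large scale are close on a ball of fixed size. The second is that parallel lines span a product, and the dimension of $\partial X$ limits how often a Euclidean factor can be split off (compare [R, Lemma 3.4]). In [R] the convex sets involved are invariant under $G$. Ours instead vary slowly from point to point. In Section 3 this gives a finite, but very large, upper bound.

The bound is made sharp by a theorem which does not need curvature. Radial structures are defined in Section 4. Infinite CAT(0) groups and infinite automatic groups have them.

**Theorem 4.6.** *Let $G$ be a group of type $FP_\infty$ and of finite asymptotic dimension. Suppose $m\ge1$ is the largest integer with $H^m(G;\mathbb ZG)\neq0$. Then $m\le\operatorname{asdim}G\le m+1$. If $G$ has a radial structure, then $\operatorname{asdim}G=m$.*

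Finiteness cannot be dropped from the first assertion, by Sapir's examples [Sa]. The closest earlier work is Dranishnikov's [D1], which contains the lower bound and the idea of lowering asymptotic dimension by obstruction theory with bounded cochains. A precedent for the bound $m+1$ is Yamauchi's theorem [Ya] that a family of graphs of growing girth has asymptotic dimension at most two or infinite.

**Corollary 4.8.** *The asymptotic dimension of a finitely generated Coxeter group is its virtual cohomological dimension. The mapping class group of a closed orientable surface of genus $g\ge2$ has asymptotic dimension $4g-5$.*

For mapping class groups, finiteness is due to Bestvina, Bromberg and Fujiwara [BBF]. The best earlier upper bound known to us is quadratic in $g$ [BHS].

We close with two questions that we do not answer. Our argument uses compactness, so it gives no linear control on the covers it produces.

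**Question.** Is the Assouad–Nagata dimension of a CAT(0) group also $\dim\partial X+1$? Does the value $m+1$ in Theorem 4.6 ever occur?

## 2 CAT(0) preliminaries

In this section and the next, $G$ acts geometrically (properly, cocompactly and by isometries) on an unbounded proper CAT(0) space $X$. Fix $o\in X$, put $\Gamma=Go$, and rescale so that every point is within distance $1$ of $\Gamma$. Balls are closed. Let $\nu(t)$ be the maximum over $p\in X$ of the number of $g\in G$ with $go\in B(p,t)$.

**Definition 2.1** (Asymptotic dimension). A partition has *$\lambda$-multiplicity* at most $N$ if each set of diameter at most $\lambda$ meets at most $N$ parts. A metric space has $\operatorname{asdim}\le N$ if for each $\lambda$ it has a partition into uniformly bounded sets of $\lambda$-multiplicity at most $N+1$.

This is a quasi-isometry invariant. For a finitely generated group there is an equivalent condition [BD, Theorem 19]: for each $\varepsilon>0$ there is an $\varepsilon$-Lipschitz map to a simplicial complex of dimension at most $N$ such that the preimages of the open vertex stars are uniformly bounded. We call such a map *cobounded*. Complexes carry the $\ell^1$ distance between barycentric coordinates.

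**Theorem 2.2** ([Sw, Theorem 12], [GO]). *The dimension $d$ of $\partial X$ is finite, $H^{d+1}(G;\mathbb ZG)\ne0$, and $H^q(G;\mathbb ZG)=0$ for $q>d+1$.*

**Remark 2.3.** We use the following facts. For (1)–(4) see [BH], and for (5) see [St, Proposition 2.4 and Corollary 2.5].

1. Projection to a closed convex set $C$ is $1$-Lipschitz. The distance to $C$ is convex, and does not increase along a ray ending in $\partial C$. The distance between asymptotic rays does not increase.
2. The boundary of a $k$-flat is an isometrically embedded round sphere in the Tits boundary and an embedded sphere in $\partial X$. Points at Tits distance less than $\pi$ are joined by a unique Tits geodesic.
3. The lines parallel to a given line fill a closed convex set that splits off $\mathbb R$. Every closed convex set splits as $C=E\times Y$, where $E$ is Euclidean and its translations are exactly the Clifford translations of $C$. We write $\operatorname{eu}(C)=\dim E$.
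4. If $z\in\partial(\mathbb R^j\times W)$ is not in $\partial\mathbb R^j$, its Busemann function is an affine function on $\mathbb R^j$ plus a positive multiple of a Busemann function on $W$.
5. The function $d(\cdot,p)^2-d(\cdot,p')^2$ is $2d(p,p')$-Lipschitz. If $y,y'$ are the midpoints of $[u,v]$ and $[u',v']$, then
$$d(y,y')^2\le\tfrac12d(u,u')^2+\tfrac12d(v,v')^2-\tfrac14\big(d(u,v)-d(u',v')\big)^2.$$

By (2) and Theorem 2.2, flats in $X$ have a largest dimension, which we call $n$. Points count as flats.

**Definition 2.4** (Pointed convex sets). Let $\mathcal K$ be the set of pairs $(C,p)$ with $C\subset X$ closed and convex and $p\in C$. For $R\ge1$, write $C\sim_{R,p}C'$ if $|d(z,C)-d(z,C')|\le1/R$ for all $z\in B(p,R)$. Say that $(C,p)$ is *$R$-close* to $(C',p')$ if moreover $d(p,p')\le1/R$. This defines convergence in $\mathcal K$.

**Remark 2.5.** By cocompactness and Arzelà–Ascoli, each sequence in $\mathcal K$ has a subsequence that converges after translation by elements of $G$. If $(C_i,p_i)\to(C,p)$ and $\operatorname{eu}(C_i)\ge k$, the actions of $\mathbb R^k$ by translations subconverge to such an action on $C$. Thus $\operatorname{eu}(C)\ge k$. If $\operatorname{eu}(C_i)=\operatorname{eu}(C)$ for all $i$, the splittings $E_i\times Y_i$ converge to that of $C$.

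We also need two facts from topology.

**Theorem 2.6.**
1. *The orbit map of a free action of a compact Lie group on a compact metrizable space has local sections* [Bre, II.5.8].
2. *A map from a compact metrizable space of dimension at most $D$ to $\mathbb R^{D+1}$ is a uniform limit of maps that miss $0$* [HW, VI.1].

## 3 Geometric results

We start with a quantitative comparison of geodesics. For $d(c,x)\ge3$, let $p(c,x)$ be the point of $[c,x]$ at distance $3$ from $c$. Convexity gives
$$d\big(p(c,x),p(c,y)\big)\le\frac{6\,d(x,y)}{d(c,x)}.\tag{3.1}$$
The squares of these errors are summable as $c$ walks towards $x$. We exploit this as in Kakutani's theorem on product measures [Ka]. The conclusion is Yu's property A [Yu].

**Lemma 3.1.** *Given $r,\varepsilon>0$ there is $S$ with the following property. For every $Z\subset\Gamma$ there are probability measures $\mu_x$ on $Z\cap B(x,S)$, for $x\in Z$, such that $\|\mu_x-\mu_y\|_1\le\varepsilon$ whenever $d(x,y)\le r$.*

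*Proof.* For $p\in X$ let $a_p\in\ell^2(\Gamma)$ be the unit vector proportional to $c\mapsto\max(0,2-d(c,p))$. The map $p\mapsto a_p$ is $L$-Lipschitz with $L=\sqrt{2\nu(2)}$.

Take an integer $s\ge2r+3$. Let $\theta$ equal $\pi/2$ on $[0,s]$, vanish on $[2s,\infty)$, and be affine in between. For $c,x\in\Gamma$, put $t=d(c,x)$ and define
$$\mu_x^c=\sin^2\theta(t)\,\delta_c+\cos^2\theta(t)\sum_{c'}a_{p(c,x)}(c')^2\,\mu_x^{c'}.$$
The second term is absent if $t\le s$. Each $c'$ that occurs has $d(c',x)<t-1$, so the recursion terminates. The result is a probability measure on $B(x,2s)$.

Let $A_x(c)=(\sin\theta(t),\cos\theta(t)\,a_{p(c,x)})$, a unit vector in $\mathbb R\oplus\ell^2(\Gamma)$. If $d(x,y)\le r$, then
$$\|A_x(c)-A_y(c)\|\le\frac{Mr}{\max(t,s)},\qquad M=12L+5.$$
Indeed the vectors agree if $t\le s-r$. Otherwise use (3.1), and note that the two values of $\theta$ differ by at most $\pi r/2s$ and agree if $t\ge3s$.

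Put $B(c)=\sum_w\sqrt{\mu_x^c(w)\mu_y^c(w)}$. By Cauchy–Schwarz,
$$1-B(c)\le\tfrac12\|A_x(c)-A_y(c)\|^2+\max_{c'}\big(1-B(c')\big),$$
where $c'$ runs over the points occurring in the recursion for $\mu_x^c$. The integer part of $d(c,x)$ drops at each step. Hence
$$1-B(o)\le\tfrac12M^2r^2\sum_{i\ge0}\max(i,s)^{-2}\le\frac{3M^2r^2}{2s}.$$
Since $\|\mu_x^o-\mu_y^o\|_1^2\le8(1-B(o))$, this norm is at most $\varepsilon$ for large $s$. Push the measures $\mu_x^o$ forward by a nearest point map $\Gamma\to Z$, and take $S=4s$. ∎

**Definition 3.2** (Fields). An *$R$-field* on $Z\subset\Gamma$ is a map $x\mapsto(C_x,p_x)\in\mathcal K$ such that $\sup_xd(x,p_x)<\infty$ and, whenever $d(x,y)\le R$,
$$d(p_x,p_y)\le d(x,y)+1/R\qquad\text{and}\qquad C_x\sim_{R,p_x}C_y.$$
A set $\mathcal S\subset\mathcal K$ is *good* if there is $N$ such that for every $\lambda$ there is $R$ with the following property. Each $Z$ carrying an $R$-field with values in $\mathcal S$ has a partition into uniformly bounded sets of $\lambda$-multiplicity at most $N$.

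If each value of a $3R$-field is $3R$-close to a member of $\mathcal S$, those members form an $R$-field. So in the definition of good we may allow values that are only $R$-close to members of $\mathcal S$.

We will show that flats are good, and then reduce the general case to this one. Fix $k\ge1$. Let $\Sigma$ be the set of boundaries of $k$-flats. Let $\Sigma_t$ consist of the boundaries of $k$-flats meeting $B(o,t)$, with the Hausdorff topology on closed subsets of $\partial X$.

**Lemma 3.3.** *$\Sigma_t$ is compact, of dimension at most $D=2k\dim\partial X$.*

*Proof.* The isometric embeddings $f\colon\mathbb R^k\to X$ with $f(0)\in B(o,t)$ form a compact space, which maps continuously onto $\Sigma_t$. By Remark 2.3(2), the boundary map $\partial f\colon S^{k-1}\to\partial X$ is determined by its values at the $2k$ points $\pm e_i$. So the boundary maps form a compact subspace of $(\partial X)^{2k}$. The group $O(k)$ acts freely on it with quotient $\Sigma_t$. By Theorem 2.6(1), $\Sigma_t$ embeds locally in $(\partial X)^{2k}$. ∎

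The next proof combines a greedy selection with general position. This follows the pattern of the long thin covers of flow spaces in [BLR, KR].

**Proposition 3.4.** *The set of pointed flats is good.*

*Proof.* Dividing $Z$ into $n+1$ pieces, we may assume that the field consists of flats $F_x$ of one dimension $k$. Given $\lambda$, let $r=\lambda+1$ and require $R\ge r$. In this proof we identify $g$ with $go$ when measuring distances. Choose $g_x\in G$ within $1$ of $p_x$.

It suffices to find labels $\ell(x)\in G$ within $2r+5$ of $p_x$ that take a bounded number of values, independent of $\lambda$, on each set of diameter at most $\lambda$. If $k=0$, then $\ell(x)=g_x$ takes at most $\nu(2)$ values. So assume $k\ge1$.

*Tests.* Let $\sigma\in\Sigma$. For $\xi\in\sigma$ write $-\xi$ for its antipode in $\sigma$, and $c(g,\xi)$ for the point at distance $r$ from $go$ on the ray to $\xi$. Let $K(g,\sigma)$ be the union of the segments $[go,c(g,\xi)]$ over $\xi\in\sigma$. Define
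$$u(\sigma)=\max_{\xi\in\sigma}d\big(o,\text{midpoint of }[c(1,\xi),c(1,-\xi)]\big),\qquad v_s(\sigma)=d(so,K(1,\sigma)),$$
for $s\in G$ with $d(o,so)<r+2$. These functions are continuous on each $\Sigma_t$.

Colour $G$ with colours $1,\dots,J$ so that distinct elements within $2r+4$ of each other get different colours. Put $\Lambda=(J+1)(2r+4)$ and $W=\{g:d(o,go)\le\Lambda\}$. Let $\chi$ be a second finite colouring, which separates distinct elements within $2\Lambda$ of each other. For each value $a$ of $\chi$, take functions
$$f_{a,*}=u-\tfrac52,\qquad f_{a,s}=v_s-\tfrac32.$$

We perturb these continuously on $\Sigma_{\Lambda+2}$, by less than $1/2$, so that the following holds. For any $D+1$ distinct indices $\alpha_i$ and any $w_i\in W$, the functions $f_{\alpha_i}\circ w_i^{-1}$ have no common zero on $\Sigma_2$. Each of these finitely many conditions is open. Each is dense by Lemma 3.3, Theorem 2.6(2) and Tietze's theorem, because functions with distinct indices can be perturbed independently. By compactness there is $\tau>0$ such that, at each point of $\Sigma_2$, some member of each such family exceeds $\tau$ in absolute value.

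The *tests at $g$* are the conditions $f_{\chi(g),*}(g^{-1}\sigma)<0$ and $f_{\chi(g),s}(g^{-1}\sigma)<0$. Call $g$ *eligible* for $\sigma$ if the first holds. Let $Q(g,\sigma)$ be the set of $gs$ for which the second holds. Then:

* $g$ is eligible if $u(g^{-1}\sigma)\le2$, and only if $u(g^{-1}\sigma)<3$;
* $Q(g,\sigma)$ contains all elements within $1$ of $K(g,\sigma)$, and only elements at distance less than $2$ from it.

*Labels.* Fix $\sigma$ and go through the colours $1,\dots,J$ in order. Declare $g$ a *marker* if it is eligible and $Q(g,\sigma)$ misses $Q(g',\sigma)$ for all markers $g'$ of earlier colours. The sets $Q$ of distinct markers are disjoint, and the set $Q$ of an eligible element meets that of some marker.

Put $\sigma_x=\partial F_x$. Since $g_x$ is within $1$ of $F_x$, comparison with rays in $F_x$ gives $u(g_x^{-1}\sigma_x)\le2$. So $g_x$ is eligible for $\sigma_x$. Let $\ell(x)$ be a marker for $\sigma_x$ such that $Q(\ell(x),\sigma_x)$ meets $Q(g_x,\sigma_x)$.

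*Counting.* Let $A\subset Z$ have diameter at most $\lambda$, and fix $x_0\in A$. For $y\in A$, the status of all possible labels of $y$, and their sets $Q$, are determined by the tests at the elements of $g_{x_0}W$. These tests have distinct indices.

By compactness, for large $R$ the relation $F_{x_0}\sim_{R,p_{x_0}}F_y$ forces the test functions to change by at most $\tau$ between $\sigma_{x_0}$ and $\sigma_y$. This $R$ is independent of the field, as one sees by translating by $g_{x_0}^{-1}$. So all but at most $D$ tests have the same outcome for every $y\in A$. Thus $A$ falls into at most $2^D$ classes on which all the outcomes agree.

Fix a class, a point $x$ in it, and put $F=F_x$ and $\sigma=\sigma_x$. For $y$ in this class, $g=\ell(y)$ is a marker for $\sigma$. As $g_y$ is within $2$ of $F$, the set $Q(g_y,\sigma)$ is within $4$ of $F$. So $K(g,\sigma)$ has a point within $6$ of $F$, and hence $d(c(g,\xi),F)\le6$ for some $\xi\in\sigma$. Eligibility and convexity give
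$$d(go,F)\le3+\tfrac12\big(6+d(go,F)\big),$$
so $d(go,F)\le12$.

It follows that $Q(g,\sigma)$ lies within $14$ of $F$, and within $4r+7\le11r$ of $p_x$. There are at most $(23r)^k\nu(15)$ elements in this region. On the other hand, the disc of radius $r$ in $F$ about the projection of $go$ lies within $13$ of $Q(g,\sigma)$. Comparing volumes gives $|Q(g,\sigma)|\ge(r/13)^k$. By disjointness the class has at most $299^k\nu(15)$ labels. So $A$ has at most $2^D299^k\nu(15)$ labels. ∎

**Theorem 3.5.** *$G$ has finite asymptotic dimension.*

*Proof.* The map $x\mapsto(X,x)$ is an $R$-field on $\Gamma$ for every $R$, so it suffices to show that $\mathcal K$ is good.

For $0\le j\le n$, let $\mathcal K_j$ consist of the pairs $(C,p)$ such that $C$ embeds isometrically in a closed convex set $P\subset X$ with $\operatorname{eu}(P)\ge j$. Let $\mathcal K_{j,k}$ be the subset on which $\operatorname{eu}(C)\ge k$. These sets are closed by Remark 2.5. Let $\mathcal K_{n+1}$ be the set of pointed flats, which lies in every $\mathcal K_j$.

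Now $\mathcal K_{n+1}$ is good, $\mathcal K_{j,n+1}$ is empty, $\mathcal K_{j,0}=\mathcal K_j$, and $\mathcal K_0=\mathcal K$. By descending induction it is enough to prove, for $j,k\le n$, that *if $\mathcal K_{j+1}$ and $\mathcal K_{j,k+1}$ are good, then so is $\mathcal K_{j,k}$.*

We use the following construction. Let $(C,p)\in\mathcal K$ with $C=E\times Y$. For $z\in X$, let $\bar z$ be the $Y$-coordinate of its projection to $C$. Given $T,\eta>0$ and a finitely supported probability measure $\mu$ on $X$, define a function on $Y$ by
$$\Psi(u)=\int\sqrt{1+d(u,\bar z)^2}\,d\mu(z)+\frac{d(u,\bar p)^2}{2T}.$$
By strong convexity it has a unique minimizer $u_0$, and
$$\Psi(u)\ge\Psi(u_0)+d(u,u_0)^2/2T.\tag{3.2}$$
The integral is $1$-Lipschitz, so $d(u_0,\bar p)\le T$. Let $q\in C$ have the $E$-coordinate of $p$ and the $Y$-coordinate $u_0$. Put
$$C^*=E\times\{u:\Psi(u)\le\Psi(u_0)+\eta\}.$$
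With $T,\eta$ and $\operatorname{eu}(C)$ fixed, $(C^*,q)$ depends continuously on $(C,p)$ and on the positions and weights of a bounded number of atoms of $\mu$. This follows from Remark 2.5, uniqueness of $u_0$, and convexity of $\Psi$.

Given $\lambda$, choose $R_0$ which works for both $\mathcal K_{j+1}$ and $\mathcal K_{j,k+1}$, allowing $R_0$-close values. Lemma 3.6 below gives $\eta$ and $T$, with $T\ge100R_0^4/\eta$, such that the construction has the following property.

> $(*)$ If $(C,p)\in\mathcal K_j$ and $\operatorname{eu}(C)=k$, then for every $\mu$ either $(C^*,q)$ is $R_0$-close to a member of $\mathcal K_{j+1}$, or $(C,q)$ is $R_0$-close to a member of $\mathcal K_{j,k+1}$.

Put $\varepsilon=1/(2R_0T)$, and let $S$ be given by Lemma 3.1 for $r=R_0$.

Let $Z$ carry an $R$-field with values in $\mathcal K_{j,k}$, where $R\ge R_0$. Let $Z_1$ be the set of points whose value is $R_0$-close to a member of $\mathcal K_{j,k+1}$, and let $Z'=Z\setminus Z_1$. Apply Lemma 3.1 to $Z'$. For $x\in Z'$, apply the construction to $(C_x,p_x)$ and the image of $\mu_x$ under $w\mapsto p_w$.

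We claim that for large $R$ both $(C_x^*,q_x)$ and $(C_x,q_x)$ are $R_0$-fields on $Z'$. Granting this, $(*)$ divides $Z'$ into two sets to which the inductive hypotheses apply. They also apply to $Z_1$, and multiplicities add. So only the claim remains.

First take a single set $C$, with two points satisfying $d(p,p')\le R_0$ and two measures satisfying $\|\mu-\mu'\|_1\le\varepsilon$. By Remark 2.3(5), $\Psi-\Psi'$ is $\kappa$-Lipschitz, where $\kappa=\varepsilon+d(\bar p,\bar p')/T$. Adding the two instances of (3.2) gives $d(u_0,u_0')\le\kappa T$. Hence
$$d(q,q')\le d(p,p')+1/(2R_0).\tag{3.3}$$

Suppose $\Psi(u)\le\Psi(u_0)+\eta$, and put $\rho=d(u,u_0')$. Then $\Psi'(u)\le\Psi'(u_0')+\eta+\kappa\rho$. By convexity, moving $u$ at most $\kappa\rho^2/\eta$ towards $u_0'$ puts it in the sublevel set for $\Psi'$. The same holds with the roles exchanged. For $z\in B(q,R_0)$, the projections of $z$ to $C^*$ and $C'^*$ lie within $5R_0$ of both $q$ and $q'$. Therefore
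$$|d(z,C^*)-d(z,C'^*)|\le25\kappa R_0^2/\eta\le1/(2R_0).\tag{3.4}$$

Now suppose the claim fails at pairs $x,y$ with $d(x,y)\le R_0$, for a sequence of fields with $R\to\infty$. Translate the values so that $p_x$ stays bounded. The measures have at most $\nu(S)$ atoms, all at bounded distance from $p_x$. Along a subsequence all the data converge, and $C_x$ and $C_y$ have the same limit $C$. Since $x\notin Z_1$, we have $\operatorname{eu}(C)=k$. By continuity, (3.3) and (3.4) hold far along the sequence with $1/R_0$ in place of $1/(2R_0)$, and with $d(x,y)$ in place of $d(p,p')$. Also $C_x\sim_{R_0,q_x}C_y$ once $R\ge T+R_0$. This is a contradiction. ∎

The remaining lemma is where Euclidean factors are split off. Averaging Busemann functions to produce affine ones is an idea of Adams and Ballmann [AB].

**Lemma 3.6.** *Given $R_0$, statement $(*)$ holds whenever $\eta$ is small enough and $T$ is large enough.*

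*Proof.* Otherwise take counterexamples with $\eta_i\to0$ and $T_i\to\infty$. After translating and passing to a subsequence, $(C_i,q_i)\to(C,q)$ and $(C_i^*,q_i)\to(C^*,q)$, where
$$(C,q)\in\mathcal K_j\setminus\mathcal K_{j,k+1},\qquad(C^*,q)\notin\mathcal K_{j+1}.$$
So $\operatorname{eu}(C)=k$ and the splittings converge. Identify $Y_i$ and $Y$ with the fibres through $q_i$ and $q$, and write $C^*=E\times Y^*$.

For $z\in X$ put $\beta_z(u)=\sqrt{1+d(u,z)^2}-\sqrt{1+d(q,z)^2}$. For $z\in\partial X$ let $\beta_z$ be the Busemann function vanishing at $q$. These functions are convex, and jointly continuous in $u\in X$ and $z\in X\cup\partial X$.

Pass to a further subsequence so that three things converge. The images of $\mu_i$ under $z\mapsto\bar z$ converge to a probability measure $\mu_\infty$ on $Y\cup\partial Y$. The numbers $d(q_i,\bar p_i)/T_i$ converge to some $s\in[0,1]$. The points $\bar p_i$ converge to some $w$, which lies in $\partial Y$ if $s>0$. Then $\Psi_i-\Psi_i(q_i)$ converges to
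$$\Psi=\int\beta_z\,d\omega(z),\qquad\omega=\mu_\infty+s\delta_w.$$
We have $\Psi\ge0$ on $Y$ and $\Psi=0$ on $Y^*$. By convexity and continuity, $\beta_z$ is affine on $Y^*$ for every $z\in\operatorname{supp}\omega$.

If some such $z$ lies in $Y$, then $\beta_z$ is strictly convex, so $Y^*$ is a point. Then $C^*$ is a flat, a contradiction. Thus $\operatorname{supp}\omega\subset\partial Y$. The corresponding functions $\beta_z$ are invariant under the translations of $E$. Hence they are affine on $C^*$, and $\Psi\ge0$ on all of $C$.

Fix an isometric embedding $\iota$ of $C$ in a closed convex set $P=\mathbb R^j\times W\subset X$. There are two cases.

*Case 1: some $z\in\operatorname{supp}\omega$ has $\iota(z)\notin\partial\mathbb R^j$.* By Remark 2.3(4), some Busemann function $b$ on $W$ is affine on the projection $W_0$ of $\iota(C^*)$. Let $\varphi_t$ move points of $W$ a distance $t$ towards the centre of $b$. Take $u,v\in W_0$, and let $y$ and $y_t$ be the midpoints of $[u,v]$ and $[\varphi_tu,\varphi_tv]$. Then $b(y_t)\le b(y)-t$, so $d(y,y_t)\ge t$. Remark 2.3(5) now gives $d(\varphi_tu,\varphi_tv)=d(u,v)$.

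Thus each $(\mathrm{id}\times\varphi_t)\circ\iota$ embeds $C^*$ isometrically in $P$. Let $t\to\infty$, translate back by $G$, and take a limit. We obtain an embedding of $C^*$ in a convex set $\mathbb R^j\times W_\infty$. The flow lines converge to mutually parallel lines in $W_\infty$, one through the projection of each point of the image. By Remark 2.3(3), the image lies in a closed convex set that splits off $\mathbb R^{j+1}$. So $j<n$ and $(C^*,q)\in\mathcal K_{j+1}$, a contradiction.

*Case 2: every $z\in\operatorname{supp}\omega$ corresponds to a unit vector $v_z\in\mathbb R^j$.* Let $V$ be the closed convex cone of vectors $v$ with $\iota(C)+tv\subset\iota(C)$ for all $t\ge0$. It contains each $v_z$, and so contains $\bar v=\int v_z\,d\omega$. At the point $\iota^{-1}(\iota(q)+\bar v)$ the value of $\Psi$ is $-|\bar v|^2$. Hence $\bar v=0$.

Fix $z_0\in\operatorname{supp}\omega$. For each open neighbourhood $U$ of $z_0$, the vector $-\int_Uv_z\,d\omega$ equals the integral over the complement of $U$, so it lies in $V$. Dividing by $\omega(U)$ and shrinking $U$ gives $-v_{z_0}\in V$. So $v_{z_0}$ induces a Clifford translation of $C$ whose axes end at $z_0\in\partial Y$. But the axes of Clifford translations end in $\partial E$. This contradiction completes the proof. ∎

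## 4 Group theory consequences

In this section $G$ is any finitely generated infinite group, with a word metric $d$.

A *$q$-simplex* is a $(q+1)$-tuple in $G$. It is *$r$-small* if its diameter is at most $r$. Let $C_q$ be the free abelian group on the $q$-simplices, so that $C_*$ is the standard free resolution of $\mathbb Z$. A *cochain* is any real function on simplices. We write $cT$ for a cochain $c$ composed with a map $T$ of chains, so that $\delta c=c\partial$.

A homomorphism $T$ between chain groups is *controlled* if for every $r$ there is $r'$ such that, for each $r$-small $\sigma$, the chain $T\sigma$ has $\ell^1$ norm at most $r'$ and lies within $r'$ of $\sigma$. Equivariant maps are controlled. A map $G\to G$ of bounded displacement induces a controlled chain map, which is homotopic to the identity by the controlled prism operator.

**Lemma 4.1.** *Suppose $G$ has type $FP_\infty$ and $\operatorname{asdim}G=N<\infty$.*
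1. *$H^q(G;\mathbb ZG)=0$ for $q>N$.*
2. *If $m\ge1$ and $H^q(G;\mathbb ZG)=0$ for all $q>m$, then for each $q>m$ there is a controlled $H\colon C_{q-1}\to C_q$ with $\partial H\partial=\partial$.*

*Proof.* Let $F_*$ be a free resolution of finite type. Each $F_q$ has a $\mathbb Z$-basis consisting of finitely many copies of $G$, so control makes sense for $F_*$ too. Its finitely supported integer cochains compute $H^*(G;\mathbb ZG)$ [Bro, VIII.7]. Choose equivariant chain homotopy inverses $i\colon F_*\to C_*$ and $p\colon C_*\to F_*$.

Let $q>N$, and choose $r$ so that $i(F_q)$ involves only $r$-small simplices. Take a partition into uniformly bounded sets of $r$-multiplicity at most $N+1$, and collapse each part to one of its points. Follow this by the chain map which kills tuples with a repeated entry and sorts the others, with sign, in a fixed total order on $G$. The composite is homotopic to the identity by a controlled homotopy, and it kills $i(F_q)$. Therefore
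$$\mathrm{id}=\partial k'+k\partial\quad\text{on }F_q,$$
with $k$ and $k'$ controlled. This proves (1). It also gives $\partial k\partial=\partial$ on $F_q$.

Now descend. Suppose $q>m$ and $k\colon F_q\to F_{q+1}$ is controlled with $\partial k\partial=\partial$. Put $\pi=\mathrm{id}-\partial k$. For a basis element $e$ of $F_q$ with dual cochain $e^*$, the cochain $e^*\pi$ is a finitely supported cocycle. Up to translation only finitely many pairs $(e,e^*\pi)$ occur. So $e^*\pi=u_e\partial$ for integer cochains $u_e$ that are uniformly bounded and supported uniformly close to $e$. Then $k_1(\tau)=\sum_eu_e(\tau)e$ is controlled and $k_1\partial=\pi$. Hence $\partial k_1\partial=\partial$.

Thus in each degree $q>m$ we have a controlled $k_1\colon F_{q-1}\to F_q$ with $\partial k_1\partial=\partial$. Write $\mathrm{id}-ip=\partial s+s\partial$ with $s$ equivariant, and take $H=ik_1p+s$. ∎

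For such an $H$, every $q$-cocycle $z$ satisfies
$$z=\delta(zH),\tag{4.1}$$
because $\sigma-H\partial\sigma$ is a cycle, and hence a boundary.

**Definition 4.2** (Radial structure). A *radial structure* consists of an unbounded *height* function $h\colon G\to[0,\infty)$, maps $P_a\colon G\to G$ for $a\ge0$, and a constant $A$, such that:

1. $|h(x)-h(y)|\le A\,d(x,y)$ and $d(P_ax,P_by)\le A(d(x,y)+|a-b|+1)$;
2. $P_ax=x$ if $a\ge h(x)$, and $|h(P_ax)-a|\le A$ if $a\le h(x)$.

**Lemma 4.3.** *Infinite CAT(0) groups and infinite automatic groups have radial structures.*

*Proof.* In the CAT(0) case let $h(x)=d_X(o,xo)$. For $a<h(x)$, let $P_ax$ be an element whose orbit point is within $1$ of the point of $[o,xo]$ at distance $a$ from $o$. The conditions hold because projection to a ball is $1$-Lipschitz and the orbit map is a quasi-isometry.

In the automatic case, choose a structure in which each $x$ has a unique accepted word [E, Theorem 2.5.1]. Let $h(x)$ be the length of this word, and let $P_ax$ be represented by its prefix of length $\lfloor\min(a,h(x))\rfloor$. Condition (1) is the fellow traveller property together with the bounded length difference lemma [E, Lemma 2.3.9]. A prefix of an accepted word can be completed to an accepted word by boundedly many letters. With (1), this gives (2). ∎

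A rule that produces cochains from cochains is *local* if for every $r$ there is $r'$ such that the output vanishes on an $r$-small simplex whenever the input vanishes on all simplices within $r'$ of its first vertex. Composing with a controlled map, multiplying by a fixed function and taking integer parts are local. So are sums and composites of local rules. The height of a simplex is that of its first vertex.

The next lemma is what allows us to reach $m$ rather than $m+1$. We concentrate a cocycle near widely spaced spheres, round it there, and spread the error out again along the radii.

**Lemma 4.4.** *Suppose $G$ has a radial structure, $q\ge1$, and $H\colon C_q\to C_{q+1}$ is controlled with $\partial H\partial=\partial$. Given $\Lambda$, there are $R$ and a local rule that writes each real $q$-cocycle as*
$$\gamma=w+\delta a+e,$$
*where $w$ is an integer cocycle and $|e|\le1$ on all $\Lambda$-small simplices of height at least $R$.*

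*Proof.* Put $\pi=\mathrm{id}-\partial H$ on $C_q$. For every cochain $c$, the cochain $c\pi$ is a cocycle. It equals $c$ if $c$ is a cocycle.

Let $\ell$ be a large integer. Let $\chi$ be the indicator function of the simplices whose height is within $\ell/2$ of an odd multiple of $\ell$. Then $\gamma=\gamma'+\gamma''$, where
$$\gamma'=(\chi\gamma)\pi,\qquad\gamma''=((1-\chi)\gamma)\pi.$$

Define $\kappa'(x)=P_ax$, where $a$ is the largest even multiple of $\ell$ not exceeding $h(x)$. Define $\kappa''$ in the same way using odd multiples, with $a=0$ if there is none. Let $\varphi_t(x)=P_{\max(h(x)-t,0)}x$. All these maps have bounded displacement. Put
$$\gamma_1=\gamma'\kappa'+\gamma''\kappa'',\qquad c=\gamma_1-\lfloor\gamma_1\rfloor,\qquad w=\lfloor\gamma_1\rfloor\pi,\qquad e=\frac1\ell\sum_{t=0}^{\ell-1}c\pi\varphi_t.$$
Then $\gamma_1=\gamma_1\pi=w+c\pi$. Prism operators give local primitives for $\gamma-\gamma_1$ and $c\pi-e$. So $\gamma=w+\delta a+e$ by a local rule.

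It remains to estimate $e$. Let $\sigma$ be $\Lambda$-small, of height $h_0\ge3\ell$, and let $0\le t<\ell$. The maps $\varphi_t$ are coarsely Lipschitz uniformly in $t$. So there is $\rho$, independent of $\ell$ and $t$, such that $\pi\varphi_t\sigma$ has norm at most $\rho$ and consists of $\rho$-small simplices whose vertices have heights within $\rho$ of $h_0-t$.

Suppose $\tau$ is $\rho$-small and the heights of its vertices lie in a single interval $[i\ell,(i+1)\ell)$ with $i\ge1$. Then $\kappa'\tau$ has diameter at most $A(\rho+1)$, and height within $A$ of an even multiple of $\ell$. If $\ell$ is large, $\chi$ vanishes on every simplex of $\pi\kappa'\tau$. Thus $\gamma'\kappa'\tau=0$, and likewise $\gamma''\kappa''\tau=0$. Hence $c(\tau)=0$.

So $c\pi\varphi_t\sigma$ vanishes unless $h_0-t$ is within $\rho$ of a multiple of $\ell$. This happens for at most $2\rho+1$ values of $t$. Since $0\le c<1$, we get $|e(\sigma)|\le\rho(2\rho+1)/\ell$, which is at most $1$ for large $\ell$. Take $R=3\ell$. ∎

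**Lemma 4.5.** *Let $G$ and $m$ be as in Lemma 4.1(2). Suppose that $N>m+1$, or that $N>m$ and $G$ has a radial structure. Given $\Lambda$, there are $R$ and $\theta>0$ with the following property.*

*Let $z$ be an integer $N$-cocycle with $z=\omega+\delta\beta$, where $|\beta|\le N$ and $|\omega|\le\theta$ on $R$-small simplices. Then $z=\delta b$ for an integer cochain $b$, given by a local rule in $(z,\omega,\beta)$, such that $|b|\le2N+2$ on $\Lambda$-small simplices. In the radial case this bound is asserted only at heights at least $R$.*

*Proof.* Take $H\colon C_{N-1}\to C_N$ from Lemma 4.1, and put $\pi=\mathrm{id}-\partial H$. By (4.1), $zH$ is an integer primitive of $z$, and
$$zH=\omega H+\beta-\beta\pi.$$
Choose $R$ large and then $\theta$ small so that $|\omega H|\le1$ on $\Lambda$-small simplices.

Write the cocycle $\beta\pi$ as $w+\delta a+e$. In the radial case use Lemma 4.4. If $N-1>m$, use (4.1) in degree $N-1$ instead, with $w=e=0$. Then
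$$b=zH+w+\delta\lfloor a\rfloor=\omega H+\beta-e-\delta(a-\lfloor a\rfloor).$$
The first expression shows that $b$ is an integer primitive of $z$. The four terms of the second are bounded by $1$, $N$, $1$ and $N$. ∎

The point of Lemma 4.5 is that the bound on $b$ does not depend on $\Lambda$.

**Theorem 4.6.** *Let $G$ be a group of type $FP_\infty$ and of finite asymptotic dimension. Suppose $m\ge1$ is the largest integer with $H^m(G;\mathbb ZG)\ne0$. Then $m\le\operatorname{asdim}G\le m+1$. If $G$ has a radial structure, then $\operatorname{asdim}G=m$.*

*Proof.* Put $N=\operatorname{asdim}G$. Lemma 4.1(1) gives $N\ge m$. If the theorem fails, then $N\ge2$ and Lemma 4.5 applies. We will show that $\operatorname{asdim}G\le N-1$.

Given $\varepsilon>0$, choose an $\varepsilon$-Lipschitz cobounded map $\phi\colon G\to L$ with $\dim L\le N$. The *carrier* of a point is the smallest closed simplex containing it. We may assume that $L$ is the union of the carriers of the points $\phi(x)$.

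For each vertex $v$, choose $x_v\in G$ mapping into its open star. There is $\Lambda$ such that $d(x,x_v)\le\Lambda/2$ whenever $v$ is in the carrier of $\phi(x)$. After ordering the vertices of $L$, we regard its simplices as $\Lambda$-small simplices of $G$ through $v\mapsto x_v$. Cochains on $G$ then pull back to $L$.

Take $R$ and $\theta$ from Lemma 4.5. Enlarge $R$ so that $R\ge\Lambda$ and so that it also serves as the locality radius for $\Lambda$-small simplices. Put $\alpha=1/(10(N+1))$. Choose an $\eta$-Lipschitz cobounded map $f\colon G\to K$ with $\dim K\le N$, where
$$2\eta R\le\alpha,\qquad4(N+1)^2\eta R/\alpha\le\theta.$$

Order the vertices of $K$, and let $c(x)$ be the first vertex at which $f(x)$ has its largest coordinate. This coordinate is at least $10\alpha$. So $v\mapsto c(x_v)$ defines a simplicial map $c\colon L\to K$, which takes the carrier of $\phi(x)$ into the carrier of $f(x)$. We will push $c$ off the $N$-simplices of $K$.

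*Bounded primitives.* Fix an $N$-simplex $\Delta$ of $K$, with vertices $0,\dots,N$ in order. Let $f_0,\dots,f_N$ be the corresponding coordinates of $f$. For $u\in[0,\alpha]^{N+1}$, let $c^u(x)$ be the first $i$ maximizing $f_i(x)+u_i$.

Let $z^u(x_0,\dots,x_N)$ be the sign of $(c^u(x_0),\dots,c^u(x_N))$ if this is a permutation, and $0$ otherwise. This is an integer cocycle on $G$. The prism operator gives $z^0-z^u=\delta\beta^u$ with $|\beta^u|\le N$. Put $z=z^0$, and let $\omega$ and $\beta$ be the averages of $z^u$ and $\beta^u$ over $u$. Then $z=\omega+\delta\beta$.

If $z^u$ is nonzero on an $R$-small simplex, then two of the numbers $f_i(x_0)+u_i$ differ by at most $2\eta R$. The proportion of such $u$ is at most $\theta$. So $|\omega|\le\theta$ on $R$-small simplices.

Let $U_\Delta$ be the set of $x$ with $f_i(x)\ge8\alpha$ for all $i$. It is bounded. In the radial case we first apply a left translation, depending on $\Delta$, to put its $\Lambda$-neighbourhood at heights at least $R$. Lemma 4.5 then gives an integer primitive $b$ of $z$, bounded by $2N+2$ on the $\Lambda$-small simplices meeting $U_\Delta$.

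Suppose $b$ is nonzero on a $\Lambda$-small simplex with first vertex $x$. By locality, each $i$ equals $c^u(y)$ for some $u$ and some $y$ within $R$ of $x$. So the numbers $f_i(x)$ differ pairwise by at most $2\alpha$. If they are all positive, they sum to $1$, because $\dim K\le N$, and then $x\in U_\Delta$. Otherwise they are all at most $2\alpha$, and $x$ is more than $\Lambda$ from $U_\Delta$.

Let $b_\Delta$ equal $b$ on the $(N-1)$-simplices of $L$ that meet $U_\Delta$, and $0$ on the others. Let $z_\Delta$ be the pullback under $c$ of the cochain dual to $\Delta$. We claim that
$$\delta b_\Delta=z_\Delta\quad\text{on }L.\tag{4.2}$$
If an $N$-simplex $\sigma$ meets $U_\Delta$, then $f$ maps its vertices into the interior of $\Delta$, so $c=c^0$ on them. Also $b_\Delta=b$ on its faces, by the previous paragraph. So both sides equal $z(\sigma)$. If $\sigma$ misses $U_\Delta$, the left side vanishes. So does the right side, since $c(\sigma)=\Delta$ would force $f_i\ge10\alpha-\eta\Lambda>8\alpha$ on $\sigma$ for all $i$. This proves (4.2).

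*Changing the map.* Each simplex of $L$ meets $U_\Delta$ for at most one $\Delta$, and then $c$ maps it into $\Delta$. Define $c'\colon L\to K^{(N-1)}$ as follows.

Keep $c$ on the $(N-2)$-skeleton and on all simplices that meet no $U_\Delta$. On an $(N-1)$-simplex $\tau$ meeting $U_\Delta$, choose a Lipschitz map to the sphere $\partial\Delta$ that agrees with $c$ on $\partial\tau$ and differs from $c$ by degree $-b_\Delta(\tau)$. If an $N$-simplex $\sigma$ meets $U_\Delta$, the resulting map $\partial\sigma\to\partial\Delta$ has degree $z_\Delta(\sigma)-\delta b_\Delta(\sigma)=0$. So it has a Lipschitz extension $\sigma\to\partial\Delta$.

Each choice depends only on a map between ordered vertex sets of size at most $N+1$ and on integers bounded by $2N+2$. We can therefore make the choices from a finite list depending only on $N$. So $c'$ is $M$-Lipschitz on every simplex, with $M=M(N)\ge1$.

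Two points of $L$ at distance $t<2$ are both within $t$ of their normalized coordinatewise minimum, which lies in both carriers. Hence $c'$ is $2M$-Lipschitz, and $c'\phi$ is $2M\varepsilon$-Lipschitz.

Finally, $c'\phi(x)$ lies in the carrier of $f(x)$. This is clear if the carrier of $\phi(x)$ meets no $U_\Delta$. If it meets $U_\Delta$, the carrier of $f(x)$ is $\Delta$ itself. So $c'\phi$ is cobounded. As $\varepsilon$ was arbitrary, $\operatorname{asdim}G\le N-1$, a contradiction. ∎

**Theorem 4.7.** *If $G$ acts geometrically on a proper CAT(0) space $X$, then $\operatorname{asdim}G=\dim\partial X+1$.*

*Proof.* If $X$ is bounded, both sides are zero. Otherwise $G$ has finite asymptotic dimension by Theorem 3.5, and a radial structure by Lemma 4.3. It is combable, and so has type $FP_\infty$ [Al]. By Theorem 2.2, Theorem 4.6 applies with $m=\dim\partial X+1$. ∎

**Corollary 4.8.** *The asymptotic dimension of a finitely generated Coxeter group is its virtual cohomological dimension. The mapping class group of a closed orientable surface of genus $g\ge2$ has asymptotic dimension $4g-5$.*

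*Proof.* For a group of type $FP_\infty$ with finite virtual cohomological dimension, that dimension is the largest $m$ with $H^m(G;\mathbb ZG)\ne0$ [Bro, VIII.6.7].

A Coxeter group has finite virtual cohomological dimension and acts geometrically on its CAT(0) Davis complex [Da]. So Theorems 2.2 and 4.7 give the first statement.

The mapping class group is automatic [Mos], and hence of type $FP_\infty$ [Al]. It has finite asymptotic dimension [BBF] and virtual cohomological dimension $4g-5$ [Ha]. Apply Lemma 4.3 and Theorem 4.6. ∎

## References

[AB] S. Adams, W. Ballmann, *Amenable isometry groups of Hadamard spaces*, Math. Ann. 312 (1998).

[Al] J. Alonso, *Combings of groups*, in: Algorithms and classification in combinatorial group theory, MSRI Publ. 23 (1992).

[BBF] M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015).

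[BCGO] M. Blufstein, V. Chepoi, H. Gui, D. Osajda, *Assouad–Nagata dimension of systolic complexes with almost flat intervals*, arXiv:2611.05763.

[BD] G. Bell, A. Dranishnikov, *Asymptotic dimension*, Topology Appl. 155 (2008).

[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer (1999).

[BHS] J. Behrstock, M. Hagen, A. Sisto, *Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups*, Proc. London Math. Soc. 114 (2017).

[BL] S. Buyalo, N. Lebedeva, *Dimensions of locally and asymptotically self-similar spaces*, St. Petersburg Math. J. 19 (2008).

[BLR] A. Bartels, W. Lück, H. Reich, *Equivariant covers for hyperbolic groups*, Geom. Topol. 12 (2008).

[Bre] G. Bredon, *Introduction to compact transformation groups*, Academic Press (1972).

[Bro] K. Brown, *Cohomology of groups*, Springer (1982).

[D1] A. Dranishnikov, *Cohomological approach to asymptotic dimension*, Geom. Dedicata 141 (2009).

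[D2] A. Dranishnikov, *On asymptotic dimension of amalgamated products and right-angled Coxeter groups*, Algebr. Geom. Topol. 8 (2008).

[Da] M. Davis, *The geometry and topology of Coxeter groups*, Princeton Univ. Press (2008).

[DJ] A. Dranishnikov, T. Januszkiewicz, *Every Coxeter group acts amenably on a compact space*, Topology Proc. 24 (1999).

[E] D. Epstein et al., *Word processing in groups*, Jones and Bartlett (1992).

[GO] R. Geoghegan, P. Ontaneda, *Boundaries of cocompact proper CAT(0) spaces*, Topology 46 (2007).

[Ha] J. Harer, *The virtual cohomological dimension of the mapping class group of an orientable surface*, Invent. Math. 84 (1986).

[HW] W. Hurewicz, H. Wallman, *Dimension theory*, Princeton Univ. Press (1941).

[Ka] S. Kakutani, *On equivalence of infinite product measures*, Ann. of Math. 49 (1948).

[KR] D. Kasprowski, H. Rüping, *Long and thin covers for flow spaces*, arXiv:1502.05001.

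[Mor] M. Moran, *Metrics on visual boundaries of CAT(0) spaces*, arXiv:1508.02110.

[Mos] L. Mosher, *Mapping class groups are automatic*, Ann. of Math. 142 (1995).

[PS] P. Papasoglu, E. Swenson, *Asymptotic dimension of 3-dimensional CAT(0) manifolds*, arXiv:2609.01819.

[R] K. Ruane, *CAT(0) groups with specified boundary*, Algebr. Geom. Topol. 6 (2006), 633–649.

[Sa] M. Sapir, *A Higman embedding preserving asphericity*, J. Amer. Math. Soc. 27 (2014).

[St] K.-T. Sturm, *Probability measures on metric spaces of nonpositive curvature*, Contemp. Math. 338 (2003).

[Sw] E. Swenson, *A cut point theorem for CAT(0) groups*, J. Differential Geom. 53 (1999).

[W] N. Wright, *Finite asymptotic dimension for CAT(0) cube complexes*, Geom. Topol. 16 (2012).

[Ya] T. Yamauchi, *Hereditarily infinite-dimensional property for asymptotic dimension and graphs with large girth*, Fund. Math. 236 (2017).

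[Yu] G. Yu, *The coarse Baum–Connes conjecture for spaces which admit a uniform embedding into Hilbert space*, Invent. Math. 139 (2000).
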